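\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Asymptotics of the Number of $t$-Stack-Sortable Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W_t(n)$ be the number of permutations in $S_n$ that are sorted by $t$ passes of West's stack-sorting map. For every sufficiently large fixed $t$, we prove that $W_t(n)=\mu_t^n\,n^{-\alpha_t+o(1)}$, where the critical exponent $\alpha_t$ comes from Brownian motion in a cone of dimension $t-1$ and has order $t^2$. The proof also gives the limit shape of a uniformly random $t$-stack-sortable permutation, which consists of three line segments meeting at a point.
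\end{abstract}

\maketitle

\section{Introduction}
West's stack-sorting map $s$ \cite{west} sends the entries of a permutation through a stack. Before an entry is pushed, all smaller entries in the stack are popped to the output, and the stack is emptied when the input runs out. A permutation $\pi$ is \emph{$t$-stack-sortable} if $s^t(\pi)$ is increasing, that is, if its stack-sorting depth is at most $t$. Let $W_t(n)$ count these permutations in $S_n$. Formulas are known for the first two values of $t$.

\begin{theorem}[Knuth \cite{knuth}, Zeilberger \cite{zeil}]
\[W_1(n)=\frac1{n+1}\binom{2n}{n}\asymp 4^nn^{-3/2},\qquad W_2(n)=\frac{2}{(n+1)(2n+1)}\binom{3n}{n}\asymp\Bigl(\frac{27}4\Bigr)^nn^{-5/2}.\]
\end{theorem}

Defant \cite{defant3} found a polynomial-time recurrence for $W_3(n)$. Using $1000$ terms, Defant, Elvey Price, and Guttmann \cite{deg} conjectured an asymptotic form with a logarithmic correction. For fixed $t\ge4$, the asymptotic results that we know of concern only the growth rate $\mu_t:=\lim_{n\to\infty}W_t(n)^{1/n}$.

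\begin{theorem}[see B\'ona \cite{bona} and Defant \cite{defant3}]
For all $t$, we have $(\sqrt t+1)^2\le\mu_t\le(t+1)^2$.
\end{theorem}

More is known about permutations that end in their least entry. Building on work of Defant \cite{defant2}, Zhang \cite{zhang1} counted these by a hook length formula, and he used it in \cite{zhang2} to show that the average depth over $S_n$ is asymptotically linear. We treat this solvable case as the leading term for all $t$-stack-sortable permutations. This determines the subexponential behavior of $W_t(n)$ for all but finitely many $t$.

\begin{theorem}\label{thm:main}
There are absolute constants $t_0,c,C>0$ such that, for each fixed $t\ge t_0$,
\[W_t(n)=\mu_t^n\,n^{-\alpha_t+o(1)}\quad(n\to\infty),\qquad\text{where}\quad ct^2\le\alpha_t\le Ct^2.\]
Here $\alpha_t=p_t+(t-1)/2$, and $p_t$ is the Brownian exponent of the simplicial cone in $\mathbb R^{t-1}$ given in Definition~\ref{def:cone}.
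\end{theorem}

In particular, $W_t(n)$ has no stretched exponential factor. The proof also shows what a typical $t$-stack-sortable permutation looks like.

\begin{corollary}\label{cor:shape}
For each $t\ge t_0$ there are constants $0<\gamma<\beta<1$ with the following property. If $\pi$ is a uniformly random $t$-stack-sortable permutation in $S_n$, then $\frac1n\sum_i\delta_{(i/n,\pi_i/n)}$ converges weakly, in probability, to a deterministic measure. This measure is uniform on each of the segments joining $(\beta,\gamma)$ to $(0,0)$, $(0,1)$, and $(1,1)$, and gives them masses $\gamma$, $\beta-\gamma$, and $1-\beta$.
\end{corollary}

We do not compute $t_0$, so small cases such as $t=4$ remain open.

The proof runs $t$ stacks in series. Typically the stacks fill at linear speed and then empty at linear speed. We split both phases into irreducible blocks and find weights under which the blocks are independent. The two phases then fit together roughly when a certain random walk stays in a cone. The main difficulty is that one block can contain a copy of the whole problem, so its length must be controlled by an induction on scales.

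Several ideas come from earlier work. Irreducible blocks go back to Kesten \cite{kesten}, and our induction resembles the bootstrap arguments used with the lace expansion \cite{slade}. Our treatment of the walk, by coupling and by cutting it into three parts, follows Denisov and Wachtel \cite{dw}.

\section{Preliminaries}

\subsection*{Histories}
Place $t$ stacks in series, and regard the output as stack $t+1$. Before an entry is pushed onto stack $k\le t$, each smaller entry of that stack is popped and pushed, by the same rule, onto stack $k+1$. We process $\pi$ on the following schedule.
\begin{itemize}
\item If the least entry not yet output lies in stack $k$, send it through the remaining stacks to the output. This is the \emph{output step} $O_k$.
\item Otherwise, read the next entry of $\pi$ and push it onto stack $1$, making all the moves that this forces. This is an \emph{input step}.
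\end{itemize}
An output step only makes pops that West's rule would make next, so the entries leave stack $k$ in the order $s^k(\pi)$. Thus $\pi$ is $t$-stack-sortable exactly when no input step produces output. In that case, its \emph{history} is the word formed by its $2n$ steps, each recorded as a sequence of moves with the values forgotten. The history determines $\pi$.

During an input step, the entries that reach a given stack arrive in increasing order, and only the last one stays. Hence the step moves some entries $e_1>\dots>e_\ell$, with $\ell\le t$, and leaves $e_k$ on top of stack $k$. There are at most $t!$ input steps. The one with $\ell=1$ is denoted by $I$. We also obtain the following fact.
\begin{equation}\label{eq:clear}
\text{After a step in which $e$ enters stack $k$, no entry less than $e$ lies in stacks $1,\dots,k$.}
\end{equation}

\begin{example}
For $t\ge2$, the history of $231$ is $I\,I'\,I\,O_1O_2O_1$, where $I'$ moves the entry $2$ to stack $2$ and then pushes the entry $3$ onto stack $1$.
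\end{example}

Histories are a variant of stack words \cite{bona}, and they can be recognized without reference to values (compare \cite{mbm}). We compare the \emph{ages} of entries by the times at which they were pushed onto their current stacks. Each stack has a base, which is older than every entry, and the base of stack $k+1$ is older than that of stack $k$.

\begin{lemma}\label{lem:age}
A word of steps that starts and ends with empty stacks, and never pops an empty stack, is a history if and only if
\begin{enumerate}
\item[(i)] no input step is immediately followed by $O_k$ with $k>1$, and
\item[(ii)] whenever an entry passes from stack $k$ to stack $k+1\le t$, the entry or base that it lands on is older than the one that it lay on.
\end{enumerate}
\end{lemma}
\begin{proof}
Say that $e$ \emph{dominates} $d$ in stack $k$ if $d$ is pushed there after the entry or base beneath $e$, and is popped before $e$. A stack obeys West's rule exactly when every entry exceeds those that it dominates. Condition (ii) says that the entries dominated by $e$ in stack $k$ have left stack $k+1$ when $e$ lands there, so it holds in a history. Condition (i) holds because an output step that follows an input step must output the entry just read.

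Conversely, label the entries in order of output. By (ii), domination in stack $k$ implies domination in stack $k+1$. So an entry exceeds all those that it dominates, and every stack obeys West's rule. By (i), the next entry to be output is not yet in the stacks when an input step begins. Hence the word follows our schedule.
\end{proof}

The next lemma is a form of the standard proof that $\mu_t\le(t+1)^2$.

\begin{lemma}\label{lem:pattern}
For any $\nu$ entries of $\pi$, the permutation that carries their order in $s^k(\pi)$ to their order in $s^{k+j}(\pi)$ belongs to a set of size at most $(j+1)^{2\nu}$ that depends only on $j$ and $\nu$.
\end{lemma}
\begin{proof}
The map $s$ creates no inversions. So two entries that are ever together in one of the stacks $k+1,\dots,k+j$ have opposite orders in $s^k(\pi)$ and $s^{k+j}(\pi)$. The permutation therefore avoids $23\cdots(j+2)1$: the first $j+1$ entries of an occurrence would occupy distinct stacks among these $j$ when the last one arrives. By \cite{bwx}, this pattern has as many avoiders as $12\cdots(j+2)$. The latter are unions of $j+1$ decreasing sequences, so there are at most $(j+1)^{2\nu}$ of them.
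\end{proof}

\subsection*{Factors, rows, and blocks}
A \emph{factor} is a consecutive subword of a history, and a \emph{prefix} is an initial one. For a factor $F$, let $|F|$ be its number of steps, $\iota(F)$ its number of input steps, and $\Delta(F)\in\mathbb Z^t$ its \emph{displacement}, the change that it makes in the stack heights. A pop in $F$ is \emph{old} if the matching push precedes $F$, and a step $O_1$ is \emph{old} if its first pop is old. A push is \emph{lasting} if the matching pop does not occur in $F$.

If a step makes a lasting push onto stack $k+1$, then it makes one onto stack $k$, because $e_k$ cannot move without displacing $e_{k+1}$. So the lasting pushes of a step are onto stacks $1,\dots,\ell$ for some $\ell$. When $\ell\ge1$, we call the step a \emph{row} of $F$ of length $\ell$, and we call the row \emph{full} if $\ell=t$. These correspond to the rows of Zhang's stack-sorting diagrams. It follows that no lasting push precedes an old $O_1$, and no old pop follows a full row. It also follows that, between steps, the top of stack $k+1$ is older than the top of stack $k$.

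Any word that can be run from empty stacks and satisfies (i) and (ii) is a prefix. Indeed, we may append $IO_1$ and then empty stacks $t,t-1,\dots,1$ in turn. We call this the \emph{standard completion}. When a factor $F$ is moved to a new context, (ii) only needs to be checked for transfers in which both entries being compared predate $F$. In particular, a factor without old pops is a prefix, and a product of prefixes is a prefix.

\begin{definition}
A factor is \emph{flat} if it has no old $O_1$ and no full row. An \emph{up-block} is a prefix whose only full row is its last step. A \emph{down-block} is a factor without lasting pushes whose only old $O_1$ is its first step.
\end{definition}

Deleting the last step of an up-block, or the first step of a down-block, leaves a flat factor. By cutting before each old $O_1$ and after each full row, we can write any factor as
\begin{equation}\label{eq:factor}
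F_0\cdot(\text{down-blocks})\cdot O_1F_1\cdot(\text{one input step})\cdot(\text{up-blocks})\cdot F_2,
\end{equation}
where $F_0,F_1,F_2$ are flat and some parts may be absent.

\begin{lemma}\label{lem:halve}
If $F$ is flat and $|F|\ge\lambda\ge6$, then $F$ contains a flat factor with length in $[\lambda/3,\lambda]$.
\end{lemma}
\begin{proof}
Delete the first step. If the rest is not flat, then it contains an $O_1$ that outputs the entry read in the deleted step. The two factors on either side of this $O_1$ are flat. In both cases we obtain a shorter flat factor of length at least $|F|/2-1$. Now iterate.
\end{proof}

\subsection*{Bricks and skeletons}
For positive parameters $\theta=(z,x_1,\dots,x_t)$, define the multiplicative \emph{weight}
\[\omega(F):=z^{\iota(F)}\prod_{k=1}^t x_k^{\Delta_k(F)}.\]
The weight of a set is the sum of the weights of its members. The histories of length $2n$ have weight $W_t(n)z^n$.

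A \emph{$k$-brick} is a prefix of input steps that makes exactly one push onto stack $k$, in its last step. The \emph{standard} $k$-brick reads $k$ increasing entries. Let $P_k$ be the weight of all $k$-bricks. The $t$-bricks are the up-blocks without output steps. The following insertion rule is the one behind Zhang's hook length formula \cite{zhang1,zhang2}.

\begin{lemma}\label{lem:insert}
Add a new least entry $e$ to a sequence of input steps, either by reading it before some step or by placing it on a stack at the start. Suppose that $e$ is later popped, and let $\ell$ be the greatest length of a later row. Then $e$ ends in stack $\ell+1$ and lengthens the first later row of length $\ell$. Consequently,
\begin{equation}\label{eq:rec}
P_1=zx_1,\qquad P_{k+1}=zx_{k+1}\,\frac{z\,\partial_zP_k}{1-P_k}.
\end{equation}
\end{lemma}
\begin{proof}
The other entries move as before, and $e$ is popped exactly when its stack is about to receive one of them. Stack $\ell$ is the highest stack to receive one, so all of these pushes onto stack $\ell$ are lasting. Hence $e$ reaches stack $\ell+1$ in the step that makes the first of them.

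In the standard completion of a $(k+1)$-brick, the entry in stack $k+1$ is the least entry read by the brick. So a $(k+1)$-brick corresponds to a product of $k$-bricks together with a step of the last one, before which $e$ is inserted. This gives \eqref{eq:rec}.
\end{proof}

In particular, there are $(k-1)!$ different $k$-bricks of length $k$. For integers $y_1>\dots>y_t\ge0$, the \emph{staircase} with displacement $y$ consists of $y_t$ standard $t$-bricks, then $y_{t-1}-y_t$ standard $(t-1)$-bricks, and so on, followed by $IO_1$. By Lemma~\ref{lem:age}, any word of output steps can follow a suitable staircase, and so can $O_1IO_1$. These words are therefore factors.

Now let $F$ be any factor, realized in the standard completion of a prefix that ends with $F$. We divide the entries moved by $F$ into three kinds.
\begin{itemize}
\item The \emph{transients} are both read and output in $F$. Let $\nu(F)$ be their number.
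\item Some entries are output but not read in $F$. Their initial stacks, listed in decreasing order of value, form the \emph{old word} of $F$. We give the letter $k$ weight $1/x_k$.
\item The remaining entries are not output, so they exceed those of the first two kinds. Let $f_1>\dots>f_r$ be those that are not read in $F$. The \emph{skeleton} of $F$ is the prefix of input steps that reads $f_r,\dots,f_1$ and then the other entries of this kind, in their original order.
\end{itemize}
Adding the entries of the third kind in decreasing order and applying Lemma~\ref{lem:insert}, we see that the skeleton has the same rows as $F$, and that $r<t$. In the standard completion, the relative values of these entries are determined by their final places, and hence by the skeleton. Thus $F$ is determined by the following data:
\begin{itemize}
\item its skeleton, its old word, and the initial stacks $k_1,\dots,k_r$ of $f_1,\dots,f_r$;
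\item the interleaving of the transients with the skeleton in time, their interleaving with the old word in value, and the permutation that they form.
\end{itemize}
Moreover,
\begin{equation}\label{eq:weight}
\omega(F)=\omega(\text{skeleton})\,\omega(\text{old word})\,z^{\nu(F)}\prod_{i=1}^r(zx_{k_i})^{-1}.
\end{equation}

\subsection*{Brownian motion in cones}
An open simplicial cone in $\mathbb R^d$ carries a positive harmonic function that vanishes on its boundary and is homogeneous of some degree $p>0$. We call $p$ the \emph{exponent} of the cone. Multiplying this function by $e^{-|y|^2/4}$ shows that $p+d/2$ is the least Dirichlet eigenvalue of $-\nabla^2+|y|^2/4$ in the cone. Let $Z$ be standard Brownian motion and $\tau$ its exit time. We use three known facts.
\begin{enumerate}
\item[(B1)] $\PP_y(\tau>T)\le C_d\,(e|y|^2/T)^{p/2}$.
\item[(B2)] If $E_1,E_2$ are compact subsets of the cone with nonempty interior, then there is $c>0$ such that $\PP_y(\tau>T,\ Z_T\in\sqrt T E_2)\ge cT^{-p/2}$ for all $y\in E_1$ and $T\ge1$.
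\item[(B3)] A random walk with centered steps $X$ of identity covariance can be coupled with $Z$ so that they differ by more than $v$ at some integer time up to $T$ with probability at most $C_d\,T\,\E|X|^3/v^3$.
\end{enumerate}
Fact (B2) follows from the heat kernel expansion in \cite{bs}, and (B3) is from \cite[Theorem~4]{gz}; see also \cite{dw}. For (B1), scale so that $|y|=1$. The process $e^{-v/2}Z_{e^v-1}$ is an Ornstein--Uhlenbeck process. Its killed semigroup has norm $e^{-pv/2}$ in Gaussian $L^2$, and its density at $v=1$ has norm at most $C_d$.

\section{Proof of the Main Result}
Throughout, $t$ is sufficiently large. Until we fix $t$ in the last subsection, constants do not depend on $t$. We write
\[x_k=te^{\xi_k},\qquad z=\frac{e}{t\sigma},\qquad m_0:=\lceil t^{2.02}\rceil,\qquad \|\zeta\|:=|\zeta|+\Bigl|\sum_k\zeta_k\Bigr|,\]
where $|\zeta|$ is the Euclidean norm.

\subsection*{The weight of bricks}

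\begin{lemma}\label{lem:brick}
If $\sum_k\xi_k^2\le B$ and $w\le t$, then $P_w\le\frac12$ whenever $\sigma\ge w-\frac12\log w+\sum_{k\le w}\xi_k+C_B$.
\end{lemma}
\begin{proof}
Put $\eta_k=\frac12\min(k,w+1-k)^{-2}$ and $r_k=e^{\xi_{k+1}}(1+\eta_k)\eta_k/\eta_{k+1}$. Define $\sigma_1=2e^{1+\xi_1}$ and $\sigma_{k+1}\log(\sigma_{k+1}/\sigma_k)=r_k$. We claim that $P_k\le\eta_k$ at $\sigma=\sigma_k$. This holds for $k=1$. If it holds for $k$, then $Q_k:=-\log(1-P_k)\le\eta_k(1+\eta_k)$ at $\sigma_k$. Since $Q_k$ has nonnegative coefficients, we have $z\partial_zQ_k(z)\le Q_k(ze^\delta)/(e\delta)$ for $\delta>0$. Taking $\delta=\log(\sigma_{k+1}/\sigma_k)$ and using \eqref{eq:rec} proves the claim for $k+1$.

Now $\sum_k(\log r_k)^2=O_B(1)$, and
\[\sigma_{k+1}-\sigma_k=\sigma_{k+1}\bigl(1-e^{-r_k/\sigma_{k+1}}\bigr)=r_k-\frac{r_k^2}{2\sigma_{k+1}}+O_B(\sigma_{k+1}^{-2}).\]
Hence $\sigma_k\asymp k$, and then $\sigma_k=k+O_B(\sqrt k)$ by Cauchy--Schwarz. Summing again gives $\sigma_w=\sum_{k<w}r_k-\frac12\log w+O_B(1)$. Finally, $\sum_{k<w}r_k=w+\sum_{k<w}\log r_k+O_B(1)=w+\sum_{k\le w}\xi_k+O_B(1)$.
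\end{proof}

Choose $C_0$ so that $P_t\le\frac12$ at the \emph{trial point} given by $x_k=t+1$ and $\sigma=t-\frac12\log t+C_0$. Let $\Theta$ be the set of parameters with
\[\sum_k1/x_k\le1,\qquad P_t\le1,\qquad\sigma\le t-\tfrac12\log t+C_0+1.\]

\begin{lemma}\label{lem:theta}
The following statements hold on $\Theta$, for some constant $j_0$.
\begin{enumerate}
\item[(a)] The quantities $\sum\xi_k$, $\sum\xi_k^2$, and $\sigma-t+\frac12\log t$ are $O(1)$. In particular, $x_k\asymp t$, $z\asymp t^{-2}$, and $(t-1)!\prod_kzx_k\asymp1$.
\item[(b)] $P_{t-j}(ze^{j/2t},x)\le\frac12$ for $j_0\le j\le t/2$.
\item[(c)] $P_t\bigl(ze^{c/t},(x_ke^{\zeta_k})_k\bigr)\le C$ whenever $\|\zeta\|\le c$.
\end{enumerate}
\end{lemma}
\begin{proof}
The shortest bricks give $(t-1)!\prod zx_k\le1$. By Stirling's formula, $\sigma\ge t-\frac12\log t+\sum\xi_k-O(1)$, so $\sum\xi_k\le C$. The first condition on $\Theta$ gives $\sum(e^{-\xi_k}-1+\xi_k)\le\sum\xi_k$, and (a) follows. Then $\sum_{k\le t-j}\xi_k=O(\sqrt j)$, so Lemma~\ref{lem:brick} gives (b).

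For (c), perturb $(\log z,\log x)$ by $(\delta,\zeta)$, with norm $t|\delta|+\|\zeta\|$. If $j_0$ is large enough, Lemma~\ref{lem:brick} gives $P_{t-j_0}\le\frac12$ on the unit ball. Suppose that $t-j_0\le k<t$ and that $P_k$ is bounded on a ball of constant radius. At its center, $1\ge P_{k+1}\ge zx_{k+1}kP_k/(1-P_k)$, so $P_k\le1-c$. By convexity, $Q_k$ is bounded on a smaller ball. On half of that ball, $z\partial_zQ_k=O(t)$, and hence $P_{k+1}=O(1)$. After $j_0$ rounds we obtain (c).
\end{proof}

\subsection*{The weight of short factors}
Formula \eqref{eq:weight} can lose a factor $t^{O(t)}$. To start the induction on scales, we need an estimate that outweighs this loss.

\begin{proposition}\label{prop:short}
The following statements hold on $\Theta$.
\begin{enumerate}
\item[(a)] The flat factors of length at most $m_0$ have weight $t^{O(t)}$. Those with length in $[m_0/3,m_0]$ have weight at most $\exp(-t^{1.015})$.
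\item[(b)] The blocks with length in $[t^{1.1},m_0]$ have weight at most $\exp(-t^{0.05})$.
\item[(c)] Consider blocks of length at most $t^{1.1}$ with at least one transient. The up-blocks with a given skeleton $S$ have weight $O(t^{-0.9})\,\omega(S)$, and so do the down-blocks with a given old word $S$.
\end{enumerate}
\end{proposition}
\begin{proof}
All factors in this proof have length at most $m_0$. Put $k_0=\lceil t/2\rceil$, $j=\lfloor t^{0.3}\rfloor$, and $\nu_0=\lceil t^{1.15}\rceil$.

\emph{Step 1: two types of factors.} A factor has \emph{type U} if it has no old pop from stacks $1,\dots,k_0$. It has \emph{type D} if no step before its last is a row of length at least $k_0$. Cutting after the first such row writes any factor as a factor of type D followed by one of type U.

We attach to each of these a \emph{main} sequence, of length $n_1$, and a \emph{minor} sequence, of length $n_2$. For type U, the main sequence is the skeleton followed by a standard $t$-brick, which is a product of $t$-bricks, and the minor sequence is the old word. For type D, the main sequence is the old word and the minor sequence is the skeleton.

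We write $\Lambda$ for quantities of size $t^{O(t)}$. These absorb the appended brick and the sum over $k_1,\dots,k_r$ in \eqref{eq:weight}. Up-blocks have type U, and we append nothing to their skeletons. Down-blocks have type D and empty skeletons. So for blocks we have $n_2=0$ and may take $\Lambda=1$.

The main sequences of a given length have weight at most $1$, since $P_t\le1$ and $\sum1/x_k\le1$. The minor sequences of length $n_2$ have weight at most $\Lambda e^{-cn_2}$. For type U, this is because all their letters exceed $k_0$. For type D, we turn the skeleton into a $k_0$-brick at cost $\Lambda$, by appending a standard one or by erasing its fewer than $t$ entries beyond stack $k_0$. We then apply Lemma~\ref{lem:theta}(b).

There are $\binom{n_2+\nu}{\nu}\le C^\nu e^{cn_2/2}$ interleavings of $\nu$ transients with the minor sequence. The other data about the transients can be chosen in at most $(n_1+\nu)^\nu$ ways. Since $z\asymp t^{-2}$, this proves (c). It also shows that all factors of length at most $t^{1.9}$ have weight $t^{O(t)}$. By cutting into such pieces, we find that
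\begin{equation}\label{eq:crude}
\text{all factors of length at most $m_0$ have weight at most $\exp(t^{1.13})$.}
\end{equation}

\emph{Step 2: windows.} For type U, cut the main sequence into \emph{windows} after each row of length at least $t-j$. By \eqref{eq:clear}, transients read in different windows leave stack $t-j$ in the order in which they were read.

For type D, define an \emph{$i$-sweep} to be a stretch of the old word that ends as soon as it contains a subsequence $l_i,l_{i+1},\dots,l_t$ with $l_h\le h$ for all $h$. Let $o_i>\dots>o_t$ be the corresponding entries. Repeated use of \eqref{eq:clear} shows that $o_t$ has been output by the end of the step in which $o_i$ enters stack $i+1$. The windows are the successive $j$-sweeps, of which the last may be incomplete. If a complete window lies in value between two transients, then the smaller one is output before the larger one enters stack $j$.

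Call a window \emph{long} if its length exceeds $t^{1.35}$. Call a main sequence \emph{bad} if its long windows have total length more than $t^{1.9}$. We claim that the bad sequences of length $n_1\le m_0+2t$ have weight at most $\exp(-ct^{1.2})$.

For type D, increase $1/x_1$ until the letter weights sum to $1$. The length $\ell$ of an $i$-sweep is then a sum of independent geometric variables, with parameters at least $ch/t$ for $i\le h\le t$. Hence
\begin{equation}\label{eq:sweep}
\E e^{ci\ell/2t}\le\prod_{h=i}^t(1+i/h)\le t^{Ci}.
\end{equation}

For type U, Lemma~\ref{lem:insert} builds a product of $t$-bricks from a product of $(t-j)$-bricks, one for each window, in $j$ rounds of insertions. Each round adds at most one entry to each window. Fix the number of windows, and fix which of them receive an entry in each round. The weight then factors over the windows. A window that starts as a brick $A$ and receives $d\le j$ entries contributes $\omega(A)\,|A|(|A|+1)\cdots(|A|+d-1)$. The sum of this over $A$ is at least $C^{-j}$, by Lemma~\ref{lem:theta}(a) applied to the shortest bricks. Its tail is controlled by Lemma~\ref{lem:theta}(b).

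In both cases, after normalizing, the window lengths are independent, and each equals $\ell$ with probability at most $(t\ell)^{Cj}e^{-cj\ell/t}$. For $\ell>t^{1.35}$ this is at most $e^{-c'j\ell/t}$. There are at most $n_1$ windows, and the products of at most $n_1$ different $t$-bricks have weight at most $n_1+1$. A Chernoff bound now gives the claim.

\emph{Step 3: counting transients.} Suppose that the main sequence is not bad and that $\nu\le\nu_0$. Divide the transients into three classes: those in long windows, those in short windows of even index, and those in short windows of odd index. Fix their number in each short window and their total number in long windows.

For the first class, there are at most $t^{1.9}+2\nu_0+t^{1.1}\le 2t^{1.9}$ choices per entry for the places in the main sequence and the permutation. For each other class, choose in each window the places and the order of leaving stack $t-j$ (type U) or stack $j$ (type D). This takes at most $2t^{1.35}$ choices per entry. By Step 2, it determines the order in which the whole class leaves that stack. By Lemma~\ref{lem:pattern}, a further $(j+1)^2$ choices per entry determine the permutation of the class. The three permutations can be merged in at most $3^\nu$ ways.

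Including the factor $Cz$, each transient therefore contributes at most $t^{-0.04}$. There are $O(1+n_1/t)$ windows. Summing over the numbers of transients in them gives at most $t^{-\nu/100}(1-t^{-0.03})^{-O(1+n_1/t)}$. For bad sequences we use the bound $(n_1+\nu)^\nu$ instead. So let $\mathcal M$ be any set of main sequences of length $n_1$. The factors with main sequence in $\mathcal M$, with given $n_2$, and with given $\nu\le\nu_0$ have weight at most
\begin{equation}\label{eq:count}
C\Lambda\,e^{-cn_2}\,t^{-\nu/100}\Bigl(e^{Cn_1t^{-1.03}}\omega(\mathcal M)+\exp(-t^{1.19})\Bigr).
\end{equation}

In particular, the factors of either type with $\nu=\nu_0$ have weight at most $\exp(-t^{1.15})$. A factor of type U with $\nu\ge\nu_0$ has such an initial segment, and one of type D has such a final segment. By \eqref{eq:crude}, all factors of either type with $\nu\ge\nu_0$ have weight at most $\exp(-t^{1.14})$.

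\emph{Step 4: flatness.} For an up-block, or a factor of type U without a full row, the main sequence is a single $t$-brick. So $\omega(\mathcal M)\le Ce^{-cn_1/t}$ by Lemma~\ref{lem:theta}(c).

Now take a factor of type D without an old $O_1$, and split its old word into $1$-sweeps. The entries $o_1$ of the complete sweeps leave stack $1$ in input steps, and these steps are distinct by Step 2. So there are at most $\nu+n_2$ complete sweeps. By \eqref{eq:sweep}, for any small constant $c'$ we have
\[\omega(\mathcal M)\le\min\bigl(1,\,t^{C(\nu+n_2+1)}e^{-cn_1/t}\bigr)\le e^{c'(\nu+n_2+1)}e^{-c''n_1/(t\log t)}.\]

A factor has length at most $n_1+n_2+2\nu$. So in both cases, \eqref{eq:count} shows that the factors with length in $[m,m_0]$ have weight at most
\[\Lambda t^Ce^{-cm/(t\log t)}+\exp(-t^{1.13}).\]
This proves (b), where we first delete the initial step of each down-block. It also proves (a), since a flat factor is a product of one factor from each case.
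\end{proof}

\subsection*{Critical weights}
For $N\ge m_0$, let $U_N$ and $D_N$ be the weights of the up-blocks and the down-blocks of length at most $N$. Let $\Theta_N$ be the compact set $\{\theta\in\Theta:U_N\le1,\ D_N\le1\}$. Put $\rho=\sum_{k\ge2}1/x_k$. The down-blocks without inputs have weight $1/(x_1(1-\rho))$, which equals $\frac12$ at the trial point. By Proposition~\ref{prop:short}, the blocks with transients and length at most $m_0$ have weight $o(1)$. So the trial point lies in $\Theta_{m_0}$.

Let $\phi(m)$ be the weight of all flat factors and blocks of length $m$, and set $q=1000$. Our induction hypothesis is
\begin{equation}\tag{$H_N$}
\theta\text{ maximizes $z$ on }\Theta_N,\quad\text{and}\quad\phi(m)\le m^{-q}\text{ for }m_0<m\le N.
\end{equation}
We assume $(H_N)$ until Proposition~\ref{prop:critical}.

\begin{lemma}\label{lem:balance}
We have $U_N=D_N=1$, so $\omega$ defines a random up-block $A$ and a random down-block $B$ of length at most $N$. Let $a=\Delta(A)$ and $b=-\Delta(B)$ have means $\bar a$ and $\bar b$. Then $\E|A|,\E|B|\le Ct$,
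\[C\ge\bar a_1\ge\dots\ge\bar a_t=1,\qquad\text{and}\qquad\bar b=\kappa\bar a\ \text{ with }\kappa\asymp1.\]
Moreover, $\kappa\,\E\ip\zeta a^2+\E\ip\zeta b^2\asymp|\zeta|^2$ whenever $\ip\zeta{\bar a}=0$.
\end{lemma}
\begin{proof}
The $t$-bricks and input-free down-blocks of length more than $N-2$ have weight at most $e^{-t}$. This is outweighed by the blocks $IO_1A'$, for $t$-bricks $A'$, and by the block $O_1IO_1$. Hence $U_N,D_N\le1$ forces $P_t<1$ and $\sum1/x_k<1$. By Lemma~\ref{lem:theta}(c), these strict inequalities persist near $\theta$.

If $U_N<1$ or $D_N<1$, then a small change in $x_1$ makes both inequalities strict, and we can increase $z$. If $\bar a$ and $\bar b$ are not parallel, then the same happens when we move $\log x$ in a direction $\zeta$ with $\ip\zeta{\bar a}<0<\ip\zeta{\bar b}$. So $U_N=D_N=1$ and $\bar b=\kappa\bar a$.

By Proposition~\ref{prop:short}(b) and $(H_N)$, blocks longer than $t^{1.1}$ contribute $o(1)$ to the first two moments of the length. Proposition~\ref{prop:short}(c) and Lemma~\ref{lem:theta}(c) then give $\E|A|\le Ct$ and $\E\ip\zeta a^2\le C\|\zeta\|^2$. In particular $\bar a_1\le C$. The row structure gives $a_1\ge\dots\ge a_t=1$.

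With probability $1-o(1)$, the block $B$ has no input. So $1-\rho\asymp1/t$. Conditioned on having no input, $B$ is $O_1$ followed by a geometric number $\ell$ of independent steps $O_k$ with $k\ge2$. Here $\E\ell\asymp t$, and each step has probability $\asymp1/t$. Let $\hat\zeta$ be the mean of $\zeta_k$ over one such step. Conditioning on $\ell$, we find that the second moment of $\ip\zeta b$ has order
\[\sum_{k\ge2}(\zeta_k-\hat\zeta)^2+\E(\zeta_1+\ell\hat\zeta)^2\asymp|\zeta|^2+t^2\hat\zeta^2.\]
Lemma~\ref{lem:theta}(a) gives $\hat\zeta=O(\|\zeta\|/t)$. By Proposition~\ref{prop:short}(c) and the same computation, the short down-blocks with inputs contribute $O(t^{-1.9})\sum_{\ell\le t^{1.1}}(1+\ell/t)^2\|\zeta\|^2=o(\|\zeta\|^2)$. Similarly $\E|B|\le Ct$, which together with $b_1\ge1$ gives $\kappa\asymp1$.

Finally, $\ip\zeta{\bar a}=O(|\zeta|)$ when $\sum\zeta_k=0$. Subtracting from a general $\zeta$ its average shows that $\|\zeta\|=O(|\zeta|)$ when $\ip\zeta{\bar a}=0$.
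\end{proof}

By \eqref{eq:factor}, the factors of length at most $m\le N$ have weight $t^{O(t)}m^2$. So there is a number $M=t^{O(t)}$, independent of $N$ and at least $t^t$, such that the factors of length at most $m\le2N$ have weight at most $Mm^4$. For any set $\mathcal B$ of factors and any $m\le 2N$, it follows that
\begin{equation}\label{eq:contain}
\omega\{F:|F|\le m,\ F\text{ contains a member of }\mathcal B\}\le M^2m^8\,\omega(\mathcal B).
\end{equation}
From now on, a number is \emph{large} if it is at least $M^{C}$, where $C$ may depend on auxiliary constants but not otherwise on $t$ or $N$.

\begin{definition}
Let $0<\delta<0.01$. A factor $G$ of length $m$ with $i$ old steps $O_1$ is \emph{$\delta$-regular} if
\begin{enumerate}
\item[(R1)] $|\Delta_k(G)/\bar a_k-\Delta_t(G)|\le m^{1/2+\delta}$ for all $k$,
\item[(R2)] the greatest and least heights of stack $t$ during $G$ differ by at least $m^{1-\delta}$, and
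\item[(R3)] $-\Delta_1(G)\le m^\delta i+m^{1/4}$.
\end{enumerate}
\end{definition}
Conditions (R1) and (R3) imply
\begin{equation}\label{eq:drop}
-\Delta_t(G)\le m^\delta i+2m^{1/2+\delta}.
\end{equation}

\begin{lemma}\label{lem:regular}
Fix $\delta$ and $L$. For large $m\le N$, the factors of length $m$ that are not $\delta$-regular have weight at most $m^{-L}$.
\end{lemma}
\begin{proof}
Put $\lambda=m^{1/10}$. The factors that contain $r$ disjoint flat factors with lengths in $[\lambda/3,\lambda]$ have weight at most $(Mm^4)^{r+1}\lambda^{(2-q)r}$. This is at most $m^{-L-1}$ for a suitable $r=r(L)$. Cut any other factor greedily at the ends of such flat factors. By Lemma~\ref{lem:halve} and \eqref{eq:factor}, it is a product of $O(r)$ pieces of length at most $\lambda$ and at most $2r$ \emph{runs}. Here a run is a product of up-blocks, or of down-blocks, each of length at most $\lambda+1$.

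Consider the runs of $i\le m$ blocks whose length, or some coordinate of whose displacement, is farther than $m^{\delta/2}(\sqrt i+\lambda)$ from its mean. By Bernstein's inequality, they have weight at most $\exp(-m^{\delta/4})$; the effect of truncation on the means is negligible by $(H_N)$. By \eqref{eq:contain}, we may discard the factors that contain such a run.

The remaining factors satisfy (R1), since $\bar b=\kappa\bar a$. One of their runs has length at least $m/3r$, and hence has at least $cm/(rt)$ blocks. This gives (R2). For (R3), we count old pops from stack $1$. Runs of up-blocks make none, and the short pieces make $O(rt\lambda)$. In a run of down-blocks, once one block has made such a pop, each of the $i'$ later blocks begins with an old $O_1$. These later blocks make at most $Ci'+m^{\delta/2}(\sqrt{i'}+\lambda)$ old pops from stack $1$. Summing over the runs gives (R3).
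\end{proof}

\subsection*{A random walk in a cone}
A \emph{layer} is a down-block $B$ together with a product $\mathsf A$ of $-\Delta_t(B)$ up-blocks. The weights make the layers a probability space. By $(H_N)$, the length of a layer has $(q-2)$th moment at most $M$. Its total displacement $X$ satisfies $X_t=0$ and $\E X=\kappa\bar a-\bar b=0$.

A \emph{core} $G_0$ and a sequence of layers define the nested words
\[G_i:=\mathsf A_i\,G_{i-1}\,B_i,\]
and $Y_i:=\Delta(G_i)$ is a random walk with steps distributed as $X$.

\begin{definition}\label{def:cone}
Put $g_k(y):=y_k/\bar a_k-y_{k+1}/\bar a_{k+1}$. For $2\le K\le t$, take a linear map that gives $(g_1(X),\dots,g_{K-1}(X))$ identity covariance. Let $p_K$ be the exponent of the image of the positive orthant under this map. The number $p_t$ in Theorem~\ref{thm:main} is the one obtained from the parameters of Proposition~\ref{prop:critical}.
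\end{definition}

If $\sum_k\zeta_k=0$, then $\sum_k\zeta_kX_k/\bar a_k$ has variance $\asymp|\zeta|^2$ by Lemma~\ref{lem:balance}. So the cone in Definition~\ref{def:cone} is the image of the chamber $\{y_1>\dots>y_K,\ \sum y_k=0\}$ under a linear map whose norm and inverse norm are bounded. The chamber has exponent $\binom K2$, the degree of the Vandermonde determinant. Comparing Rayleigh quotients for $-\nabla^2+|y|^2/4$ gives
\begin{equation}\label{eq:order}
p_K+(K-1)/2\asymp K^2.
\end{equation}

Fix $K$, and fix $0<\varepsilon<0.01$ with $\varepsilon p_K\le0.1$. \emph{Scales} are large integers $u_0<\dots<u_J$ with $u_h=\lfloor u_{h+1}^{1/(1+\varepsilon)}\rfloor$. A \emph{stretch} $(u,u']$ consists of the layers with indices between consecutive scales $u$ and $u'$. By (B3), the vector $(g_k(Y_i))_{k<K}$ stays within $O(u^{0.49})$ of a Brownian motion throughout a stretch, except with probability $u^{-0.4}$.

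A sequence of at most $u^2$ layers is \emph{$u$-tame} if it satisfies two conditions. First, each layer has length at most $u^{0.01}$. Second, for every $i$, any $i$ consecutive layers, up-blocks, or down-blocks have number of inputs and displacement within $u^{0.02}\sqrt i$ of the mean, in each coordinate. By the moment bound and Hoeffding's inequality, tameness fails with probability at most $u^{-2}$ for large $u$.

Call a stretch $(u,u']$ \emph{passable} if $|Y_u|_\infty\le u^{1/2+\varepsilon^2}$ and, in addition, either it is not $u$-tame or
\[g_k(Y_i)\ge-u^{1/3}\qquad\text{for all }k<K\text{ and }2u\le i\le u'/2.\]

\begin{lemma}\label{lem:pass}
\
\begin{enumerate}
\item[(a)] Given the earlier layers, a stretch is passable with probability at most $(u/u')^{(1-3\varepsilon)p_K/2}$.
\item[(b)] Suppose that the core is a product of up-blocks followed by a factor without lasting pushes, and that each $G_i$ is a prefix. If $|Y_u|_\infty\le u^{1/2+\varepsilon^2}$, then the stretch is passable.
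\end{enumerate}
Both statements also hold when the layers are numbered from the outside, so that $G_i$ is the word left after $i$ layers are removed.
\end{lemma}
\begin{proof}
For (a), the coupled Brownian motion is $O(u^{1/2+\varepsilon^2})$ at time $2u$, except with negligible probability. Shift it by $\sqrt u$ in each coordinate and apply (B1). The probability is at most $C_K(u^{1+2\varepsilon^2}/u')^{p_K/2}+2u^{-0.4}$, which gives the bound.

For (b), assume that the stretch is tame. Then $0\le Y_{i,k}\le u^{0.53}$. Let $E$ be the shortest product of initial up-blocks of $G_i$ with $\Delta_k(E)\ge Y_{i,k}$. It has at most $u^{0.53}$ blocks, all within the stretch. Hence $|g_k(E)|\le2u^{0.285}$ and $\Delta_k(E)\le Y_{i,k}+u^{0.01}$. The entries left in stack $k$ by $G_i$ were all pushed in $E$. Each entry left in stack $k+1$ shares a row with one of them, so $Y_{i,k+1}\le\Delta_{k+1}(E)$. Thus $g_k(Y_i)\ge g_k(E)-u^{0.01}\ge-u^{1/3}$.
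\end{proof}

\begin{lemma}\label{lem:peak}
Put $\delta=\varepsilon^2/4$. Let $F$ be flat, of large length $m\le N$, and suppose that all its factors of length at least $m^\varepsilon$ are $\delta$-regular. Then $F$ contains nested prefixes $G_i$, for $0\le i\le m^{1-3\delta}$, with a core as in Lemma~\ref{lem:pass}(b). The possible cores have total weight at most $M$, and for $i\ge m^\varepsilon$ we have
\[|G_i|\le i^{1+4\delta},\qquad|Y_i|_\infty\le i^{1/2+\varepsilon^2}.\]
If $F$ is a history, then the nested prefixes continue until they exhaust $F$.
\end{lemma}
\begin{proof}
Cut $F$ at the first time that stack $t$ reaches its greatest height. Since $F$ is flat, the final height is the least one, and by \eqref{eq:drop} the initial height exceeds it by at most $2m^{1/2+\delta}$. By (R2), the part before the cut ends with at least $m^{1-\delta}/3$ up-blocks, each preceded by a full row. By \eqref{eq:drop}, the part after the cut begins with a flat factor $F_0$ without lasting pushes, followed by at least $m^{1-3\delta}$ down-blocks $B_1,B_2,\dots$.

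Let $H_i=-\Delta_t(F_0B_1\cdots B_i)$. Let $G_i$ consist of the last $H_i$ up-blocks before the cut, followed by $F_0B_1\cdots B_i$. There are enough up-blocks, again by \eqref{eq:drop}. The full row that precedes $G_i$ is undisturbed during $G_i$, so $G_i$ has no old pop and is a prefix. The bound on the cores follows from $U_N=1$ and the bound on flat factors.

Since the cut is at a maximum, the height of stack $t$ varies by exactly $H_i$ during $G_i$. Writing $m'=|G_i|$, we get $(m')^{1-\delta}\le H_i\le(m')^\delta i+2(m')^{1/2+\delta}$. So $m'\le i^{1+4\delta}$, and (R1) gives the bound on $Y_i$. In a history, everything before the cut is a product of up-blocks, and everything after $F_0$ is a product of down-blocks.
\end{proof}

Take scales with $u_J=\lfloor m^{1-\varepsilon}\rfloor$ and $m^\varepsilon\le u_0\le m^{2\varepsilon}$. By Lemmas~\ref{lem:pass} and~\ref{lem:peak}, every stretch of such an $F$ is passable. For each core, this event has probability at most
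\begin{equation}\label{eq:inner}
(u_0/u_J)^{(1-3\varepsilon)p_K/2}\le m^{-(1-6\varepsilon)p_K/2}.
\end{equation}
Together with Lemma~\ref{lem:regular} and \eqref{eq:contain}, this shows that
\begin{equation}\label{eq:flat}
\text{for large $m\le N$, the flat factors of length $m$ have weight at most $m^{9-p_K/3}$.}
\end{equation}
When $K$ is a large constant, this is stronger than $(H_N)$, which lets us close the induction.

\begin{proposition}\label{prop:critical}
There is $\theta\in\Theta$ at which $\phi(m)\le m^{-q}$ for all $m>m_0$, and at which the conclusions of Lemma~\ref{lem:balance} hold with $N=\infty$.
\end{proposition}
\begin{proof}
Any maximizer on $\Theta_{m_0}$ satisfies $(H_{m_0})$. Assume $(H_N)$. We first show that
\begin{equation}\label{eq:improve}
\phi(m)\le\tfrac12m^{-q}\qquad\text{for }m_0<m\le2N.
\end{equation}
If $m\le\exp(t^{1.01})$, then Lemma~\ref{lem:halve}, Proposition~\ref{prop:short}(a), and \eqref{eq:contain} give $\phi(m)\le M^2m^8\exp(-t^{1.015})$, which suffices. Otherwise, use \eqref{eq:order} to choose an absolute constant $K$ with $p_K\ge3q+60$. Since $M=t^{O(t)}$, the number $m/6$ is large. Each word counted by $\phi(m)$ contains a flat factor with length in $[m/6,m/2]$, so \eqref{eq:flat} and \eqref{eq:contain} give \eqref{eq:improve}.

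Put $\eta=N^{-100}$. Then $U_{2N},D_{2N}\le1+\eta$ at $\theta$. Multiply $z$ by $e^{-2\eta}$ and $x_1$ by $e^\eta$. This multiplies the weight of each block by at most $e^{-\eta}$, so it gives a point of $\Theta_{2N}$. The bound on $\sigma$ is preserved, because these changes, over all doublings of $N$, increase $\sigma$ by less than $1$. So a maximizer $\theta'$ on $\Theta_{2N}$ satisfies $ze^{-2\eta}\le z'\le z$.

Let $\zeta=\log x'-\log x$. Since $\theta'\in\Theta_N$, both $\E e^{\ip\zeta a}$ and $\E e^{-\ip\zeta b}$ are at most $e^{2\eta N}$. Jensen's inequality gives $\ip\zeta{\bar a}\le2\eta N$, and therefore
\[\E\bigl[e^{-\ip\zeta b}-1+\ip\zeta b\bigr]\le C\eta N.\]
The expression in brackets is nonnegative, and each of the blocks $O_1$ and $O_1O_k$ has probability at least $ct^{-2}$. Hence $|\zeta|_\infty\le N^{-40}$. So passing from $\theta$ to $\theta'$ at most doubles the weight of a factor of length at most $2N$. By \eqref{eq:improve}, $\theta'$ satisfies $(H_{2N})$.

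These bounds also show that the parameters converge as $N$ runs through the values $2^im_0$. The conclusions pass to the limit by dominated convergence.
\end{proof}

\subsection*{Counting histories}
We now fix $t$ and the parameters of Proposition~\ref{prop:critical}, and we allow constants to depend on $t$. The arguments from \eqref{eq:contain} through \eqref{eq:flat} apply with $N=\infty$. We use them with $K=t$, and we write $p=p_t$ and $\alpha=p+(t-1)/2$.

Let $\iota$ be the number of inputs in a layer, with mean $\bar\iota$. The vector $(X,\iota)\in\mathbb Z^{t-1}\times\mathbb Z$ is strongly aperiodic. To see this, compare the layers $O_1$, $O_1O_k$ for $1<k<t$, and $O_1IO_1$, and also the layers $(A,O_1O_t)$ and $(IA,O_1O_t)$ for an up-block $A$. So the local central limit theorem applies in dimension $t$.

\begin{proposition}\label{prop:upper}
$W_t(n)z^n\le n^{-\alpha+o(1)}$.
\end{proposition}
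\begin{proof}
A history is a flat factor of length $m=2n$. By Lemma~\ref{lem:regular} and \eqref{eq:contain}, we may discard those to which Lemma~\ref{lem:peak} does not apply. Use the scales of \eqref{eq:inner}. Divide the layers of a remaining history into the inner $u_J$, the outer $u_J$, and some number $\ell\ge n^{1-\varepsilon}$ of middle layers. The inner layers contribute a factor $n^{-p/2+O(\varepsilon)}$ by \eqref{eq:inner}.

Number the outer layers from the outside, so that $Y_0=0$ and the steps are distributed as $-X$. Since $G_i$ is a prefix, the row structure gives $|Y_i|_\infty=Y_{i,1}$. Each step increases this by at most $b_1$. A regular down-block has $b_1\le2|B|^{1/4}$ by (R3). Since $p$ is large, Lemma~\ref{lem:regular} and \eqref{eq:flat} give $\PP(b_1>v)=O(v^{-1.3p})$. Truncating at $\sqrt u$ and applying the one-sided Bernstein inequality, we obtain
\[\PP\bigl(Y_{u,1}>u^{1/2+\varepsilon^2}\bigr)\le u^{-0.6p}.\]
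Let $u_h$ be the last scale at which this event occurs. The stretches after $u_{h+1}$ are passable by Lemma~\ref{lem:pass}. So the outer layers contribute at most
\begin{equation}\label{eq:outer}
u_h^{-0.6p}\,(u_{h+1}/u_J)^{(1-3\varepsilon)p/2}\le n^{-p/2+O(\varepsilon)}.
\end{equation}
The second factor is omitted if $h=J$, and \eqref{eq:inner} applies if there is no such scale. The number of choices for $h$ is bounded in terms of $\varepsilon$.

Given the core and the inner and outer layers, the middle layers have a prescribed displacement and a prescribed number $v$ of inputs. Split them into halves. The number of inputs in one half must differ from its mean by at least $|v-\ell\bar\iota|/2$. Apply Chebyshev's inequality to that half and the local limit theorem to the other. The probability is at most
\[C\ell^{-t/2}\min\bigl(1,\ell/(v-\ell\bar\iota)^2\bigr),\]
and its sum over $n^{1-\varepsilon}\le\ell\le2n$ is at most $n^{-(t-1)/2+O(\varepsilon)}$. Multiply the three bounds and let $\varepsilon\to0$.
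\end{proof}

\begin{proposition}\label{prop:lower}
$W_t(n)z^n\ge n^{-\alpha-o(1)}$.
\end{proposition}
\begin{proof}
Fix $\varepsilon$. Take scales with $u_J=\lfloor n/4\bar\iota\rfloor$ and $\log\log n\le u_0\le(\log\log n)^2$, so that $J=O(\log\log n)$. For a large constant $\Gamma$, let
\[\mathcal Q(u):=\{y\in\mathbb Z^t:y_t=0,\ |g_k(y)-\Gamma\sqrt u|\le\sqrt u\text{ for all }k<t\}.\]
Fix $y\in\mathcal Q(u_0)$. Its coordinates decrease, so we may take the staircase with displacement $y$ as the core. Consider sequences of layers with the following properties.
\begin{enumerate}
\item The inner layers are numbered $u_0+1,\dots,u_J$, and $Y_{u_0}=y$. Each stretch $(u,u']$ is $u$-tame, has $g_k(Y_i)\ge\sqrt u$ for all $k$ throughout, and ends in $\mathcal Q(u')$.
\item The same holds for the outer layers, numbered from the outside and again starting at $y$.
\item The middle layers join the two endpoints in $\mathcal Q(u_J)$ and bring the total number of inputs to $n$. Both of their halves are $u_J$-tame, and $g_k(Y_i)\ge\sqrt{u_J}$ throughout.
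\end{enumerate}

\emph{The weight of these sequences.} By (B2) and the coupling, a stretch started in $\mathcal Q(u)$ meets its conditions with probability at least $c(u/u')^{p/2}$. So (1) and (2) each have probability at least $n^{-p/2-o(1)}$. By tameness, they leave $v=n/2+o(n)$ inputs for the middle.

Let the number of middle layers be within $\sqrt n$ of $v/\bar\iota$. They have the required totals with probability at least $cn^{-t/2}$, where $c$ does not depend on $\Gamma$. By Kolmogorov's inequality, a given half fails to be tame, or moves some $g_k$ by more than $(\Gamma-2)\sqrt{u_J}$ from its fixed endpoint, with probability $O(\Gamma^{-2})+o(1)$. Applying the local limit theorem to the other half, we lose at most $(O(\Gamma^{-2})+o(1))n^{-t/2}$. For large $\Gamma$, our sequences therefore have total weight at least $n^{-p-t/2+1/2-o(1)}=n^{-\alpha-o(1)}$.

\emph{Each sequence gives a history.} We show, from the core outward, that each $G_i$ is a prefix. By induction, $\mathsf A_iG_{i-1}$ is a prefix. By Lemma~\ref{lem:age}, it suffices to prove the following for each $k<t$: just before $B_i$, the top of stack $k+1$ is older than the entry $f$ at height $Y_{i,k}$ in stack $k$.

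This is clear if $f$ was pushed in a standard $k$-brick of the staircase. Otherwise, let $E$ be the product of the up-blocks and standard bricks of $G_i$ that precede the one in which $f$ was pushed. Let $u$ be the scale of the current layer. Then
\[Y_{i,k}-u^{0.01}\le\Delta_k(E)\le Y_{i,k}\le u^{0.53}.\]
So the up-blocks of $E$ lie in at most two adjacent tame sequences, with scales at most $u^{1.01}$. Each standard brick in $E$ has $g_k=1/\bar a_k-1/\bar a_{k+1}\le0$. Hence $g_k(E)\le u^{1/3}$. Since $g_k(Y_i)\ge\sqrt u$, we get $\Delta_{k+1}(E)\ge Y_{i,k+1}+\frac12\sqrt u$. Before $B_i$, stack $k+1$ has height at most $Y_{i,k+1}+u^{0.01}$. So its top is the base or was pushed in $E$, as required.

The outermost word is thus a prefix with displacement $y$ that ends in an output step. Emptying the stacks in decreasing order completes it to a history of length $2n$. The core and these last steps together have weight $z^{O(\sqrt{u_0})}=n^{-o(1)}$.

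\emph{Multiplicity.} By tameness, outside the $u_0$ layers nearest the core, stack $t$ is lower than it is at the core. So the core lies within $n^{o(1)}$ steps of the first maximum of this stack. The position of the core determines the layers. Hence each history arises at most $n^{o(1)}$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:upper} and~\ref{prop:lower} give $W_t(n)=z^{-n}n^{-\alpha+o(1)}$. So $\mu_t=1/z$, and $\alpha\asymp t^2$ by \eqref{eq:order}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shape}]
Repeat the proof of Proposition~\ref{prop:upper} with a small fixed $\varepsilon$, and add the condition that some middle or outer layer is longer than $\sqrt n$. On its own, this event has probability at most $n^{-100}$.
\begin{itemize}
\item If it occurs in the middle, apply the local limit theorem to the other half.
\item If it occurs in one of the passable outer stretches, the factor $n^{-100}$ replaces a factor that is at least $n^{-1}$.
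\item If it occurs before those stretches, replace the first factor of \eqref{eq:outer} by $\min(u_h^{-0.6p},n^{-100})\le u_h^{-p/2}n^{-16}$, taking $u_h=1$ if there is no exceptional scale.
\end{itemize}
So these histories have weight $O(n^{-\alpha-1})$. By Proposition~\ref{prop:lower}, they form a vanishing fraction of all histories. By Bernstein's inequality and \eqref{eq:contain}, we may also assume that in every product of up-blocks or of down-blocks of length at most $\sqrt n$, the number of inputs and the displacement are within $n^{2/3}$ of their means.

With probability $1-o(1)$, the history therefore consists of $\kappa\ell+o(n)$ such up-blocks, then the word $G_{u_J}$ of length $o(n)$, and then $\ell$ such down-blocks, where $\ell=n/\bar\iota+o(n)$. Put
\[\beta:=\kappa\,\E\iota(A)/\bar\iota,\qquad\gamma:=\kappa\,\E\nu(A)/\bar\iota.\]
Blocks of both kinds contain transients with positive probability, so $0<\gamma<\beta<1$.

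The position of an entry is the number of inputs so far when it is read, and its value is the number of outputs so far when it is output. Divide both counts by $n$. Up to $o(1)$, the pair of counts moves linearly from $(0,0)$ to $(\beta,\gamma)$ during the up-blocks, and then from $(\beta,\gamma)$ to $(1,1)$ during the down-blocks. So the transients of the blocks fill these two segments uniformly.

Now take an entry left in stack $k$ after a fraction $r$ of the up-blocks. It sits at height $r\kappa\ell\bar a_k+o(n)$. Since $\bar b=\kappa\bar a$, it is output after a fraction $1-r+o(1)$ of the down-blocks. It therefore lies near $(r\beta,\,1-r(1-\gamma))$, and these entries fill the third segment uniformly.
\end{proof}

\section{Future directions}
The cone in Definition~\ref{def:cone} is a bounded linear distortion of a Weyl chamber, for which $p+d/2=(t^2-1)/2$. We expect the distortion to be small in most directions, which suggests the following refinement of Theorem~\ref{thm:main}.

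\begin{conjecture}
For each sufficiently large $t$, there is $C_t>0$ with $W_t(n)\sim C_t\,\mu_t^n\,n^{-\alpha_t}$. Moreover, $\alpha_t/t^2\to\frac12$ as $t\to\infty$.
\end{conjecture}

The local limit theorems of \cite{dw} do not apply directly. The condition in Lemma~\ref{lem:age} depends on the past of the walk, and we have not shown that the layers have $p_t$ moments.

It would also be interesting to find the least $t$ for which Corollary~\ref{cor:shape} holds. It fails for $t=1$, where almost all permutations have $o(n^2)$ inversions. Finally, we do not know whether $\alpha_t$ is irrational, a question that bears on whether $\sum_nW_t(n)z^n$ can be D-finite.

\end{document}
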